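\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Open Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notations}[theorem]{Notations}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\A{\mathbb A}
\def\BP{\mathbb P}\def\BL{\mathbb L}\def\Gm{\mathbb G_m}
\def\CF{\mathcal F}\def\CM{\mathcal M}\def\CO{\mathcal O}\def\CR{\mathcal R}
\def\MGL{\mathrm{MGL}}\def\MR{\mathrm{MR}}\def\MU{\mathrm{MU}}
\def\gp{\mathrm{gp}}\def\Spec{\mathrm{Spec}\,}\def\re{\mathrm{Re}}

\title{On the approximation conjecture of Bochnak and Kucharz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}: {\it Let $S^n$ denote the unit sphere in $\R^{n+1}$. Bochnak and Kucharz conjectured that every smooth map $S^n\to S^k$ is a limit of regular maps, that is, of rational maps without real poles. This was known for special values of $k$ and of $n-k$. We prove it for all $n$ and $k$. In particular, every element of $\pi_n(S^k)$ has a regular representative. We also prove that, for a map from any compact real algebraic set to $S^k$, approximability by regular maps depends only on the stable homotopy class.}

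\section{Introduction}

A map between real algebraic sets is {\it regular} if its coordinates are quotients of polynomials whose denominators vanish nowhere on the source. The Weierstrass theorem approximates maps into $\R^k$ by regular maps. For maps between spheres there is the following conjecture, which goes back to the work of J.~Bochnak and W.~Kucharz in 1987.

\begin{conjecture}[Bochnak--Kucharz, see \cite{BK3}]\label{conj}
For all $n,k\geq 1$, the regular maps are dense in $C^\infty(S^n,S^k)$.
\end{conjecture}

They proved in \cite{BK3} that it is equivalent to a positive answer to the following problem, studied in \cite{BK2} and \cite[Chapter 13]{BCR}.

\begin{problem}\label{prob}
Is every element of $\pi_n(S^k)$ represented by a regular map $S^n\to S^k$?
\end{problem}

Denominators are necessary: Wood \cite{W} showed that a polynomial map $S^n\to S^k$ is constant when $n\geq 2^r>k$ for some $r$. The source also matters, since every regular map $S^1\times S^1\to S^2$ is null-homotopic \cite[Chapter 13]{BCR}. Conjecture \ref{conj} was proved for $k=1,2,4$ in \cite{BK1}, using algebraic vector bundles, and for $n\leq k$ in \cite{BK3}. Explicit constructions handle several small values of $n-k$ \cite{BK2,PT}. Banecki \cite{B1} obtained further cases. He showed that the regular classes form a subgroup of $\pi_n(S^k)$, and that maps from spheres to orthogonal and unitary groups are homotopic to regular ones. As far as I know, the general case has remained open, even in the stable range.

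We settle both (\ref{conj}) and (\ref{prob}).

\begin{theorem}\label{main}
Let $n,k\geq1$. Every continuous map $S^n\to S^k$ is a uniform limit of regular maps, and every smooth one is a $C^\infty$ limit of regular maps. In particular, every element of $\pi_n(S^k)$ has a regular representative.
\end{theorem}

Part of the argument applies to an arbitrary source.

\begin{theorem}\label{stable}
Let $X$ be a compact real algebraic set and $k\geq1$. If a continuous map $f:X\to S^k$ is stably homotopic to a regular map, then $f$ is a uniform limit of regular maps.
\end{theorem}

The proof shares two themes, homotopy on a quadric and finiteness over the base, with Mandal's article \cite{M} on complete intersections. There, following Fasel, an existence problem is replaced by the homotopy class of a point on a quadric. The main observation is that a subscheme which is finite over the base, as witnessed by a monic polynomial, carries no obstruction, because it can be translated away. We regard $S^k$ as a quadric with an action of the translation group, and we allow maps that are defined only on a finite local complete intersection cover of the source. Such maps admit many more homotopies, and in the end the extra sheets are removed by a translation (\ref{key}). The remaining obstruction lies in Real cobordism (\ref{criterion}), and we show that it vanishes for spheres. The lifting theorems stated in \cite{M} rely on a lemma that was later found to be incorrect \cite{F}, and they are not used here.

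The main external results are the geometric description of algebraic cobordism in \cite{E1,E2}, a theorem of Koll\'ar and Voisin \cite{KV}, and the calculation of Real cobordism by Hu and Kriz \cite{HK}. Each is stated where it is needed.

The article is arranged as follows. In \S\ref{secCovers} we set up the space of finite covers. In \S\ref{secApprox} we show that a homotopy in this space is enough for approximation. In \S\ref{secObs} we identify its group completion and define the obstruction class. In \S\ref{secSpheres} we prove that the Real cobordism of a sphere is algebraic. Theorems \ref{main} and \ref{stable} are deduced in \S\ref{secCons}.

\section{The pre-sheaf of finite covers}\label{secCovers}

\begin{notations}\label{nota}
A variety is a reduced quasi-projective $\R$-scheme. The real points of a variety $V$ lie in an affine open subset, so they form a real algebraic set. For a real algebraic set $X$, let $\CR(X)$ be its ring of regular functions. Regular maps $X\to V(\R)$ are the same as morphisms $\Spec\CR(X)\to V$.

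Write $q(x)=\sum x_i^2$ and
$$Q^n=\{[u:v:x_1:\dots:x_n]\in\BP^{n+1}: uv=q(x)\}.$$
The map $[u:v:x]\mapsto (2x,v-u)/(u+v)$ identifies $Q^n(\R)$ biregularly with $S^n$. We embed $\A^n$ in $Q^n$ by $x\mapsto[1:q(x):x]$. Its origin is denoted by $o$, and $\infty=[0:1:0]$. Thus $S^n=\R^n\cup\{\infty\}$. Translation by $c\in\A^n$ extends to an algebraic action on $Q^n$:
\begin{equation}\label{transl}
[u:v:x]+c=[u:\,v+2\langle x,c\rangle+uq(c):\,x+uc].
\end{equation}
Throughout, $k\geq 1$ and $Y=Q^k$.
\end{notations}

\begin{definition}
Let $W$ be a smooth variety. A {\it cover} of a scheme $U$, {\it labelled} in $W$, is a diagram
$$U\stackrel{p}{\longleftarrow}Z\stackrel{g}{\longrightarrow}W$$
in which $p$ is a finite locally free local complete intersection morphism. These covers form a groupoid $\CF(W)(U)$, which is symmetric monoidal under disjoint union.

Let $P_d(W)$ classify covers of degree $d$ together with a basis of $p_*\CO_Z$. It is a Weil restriction of $W$ over an open subset of the affine scheme of structure constants, hence quasi-projective. It is smooth, because affine local complete intersections, and their maps to $W$, deform without obstruction. As a stack, $\CF(W)=\coprod_d[P_d(W)/GL_d]$. Taking homotopy orbits, put
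$$\CM(W)=\coprod_{d\geq0}P_d(W)(\R)_{hGL_d(\R)},\qquad
\CM'(W)=\coprod_{d\geq0}P_d(W)(\C)_{hGL_d(\C)}.$$
Disjoint union, written $+$, makes these spaces $E_\infty$-monoids. The superscript $\gp$ denotes group completion, regarded also as a connective spectrum.

The space $\CM(W)$ classifies real vector bundles with a continuous family of algebra structures and labels as above. Such a family over a real algebraic set $X$ is {\it regular} if it comes from a cover of $\Spec\CR(X)$. A continuous map $X\to W(\R)$ is a family of degree one.
\end{definition}

\begin{lemma}\label{trace}
The variety $P_d(Y)$ is irreducible and rational. Let $P_d^\circ\subseteq P_d(Y)$ be the open set where $Z$ is \'etale and at most one of its $d$ geometric points is labelled outside $\A^k$. The sum of the labels defines a morphism
$$\mathrm{Tr}:P_d^\circ\to Y.$$
\end{lemma}

\begin{proof}
A finite local complete intersection is smoothed by adding general constants to its local equations. So the \'etale locus is dense in $P_d(Y)$. This locus is the free quotient $(GL_d\times Y^d)/\Sigma_d$, which is birational to $\mathrm{Sym}^d(\A^{d+k})$. The latter is rational. Indeed, $d$ points with distinct first coordinates are described by a monic polynomial of degree $d$ and $d+k-1$ interpolation polynomials of degree less than $d$.

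On the open subset of $Y^d$ where $y_j\in\A^k$ for all $j\neq i$, formula (\ref{transl}) defines $y_i+\sum_{j\neq i}y_j$. These morphisms agree on $(\A^k)^d$. They therefore glue to a symmetric morphism, which descends to $P_d^\circ$.
\end{proof}

The next lemma uses the standard cyclic permutation criterion (compare \cite{BE}).

\begin{lemma}\label{telescope}
We have $\pi_0\CM(Y)=\mathbb N$, and $\CM(Y)^\gp$ is equivalent to the mapping telescope of $+\,o:\CM(Y)\to\CM(Y)$.
\end{lemma}

\begin{proof}
Every component of the manifold $P_d(Y)(\R)$ contains an \'etale algebra $\R^a\times\C^b$. As $Y(\R)$ and $Y(\C)$ are connected, all labels can be moved to $o$. The family $\R[t]/(t^2-c)$ joins $\C$ to $\R^2$. This proves the first assertion.

The map from the telescope to the group completion is acyclic \cite{RW}. So it is enough to show that the fundamental groups of the telescope are abelian. Consider the homomorphisms $\Sigma_d\to\pi_1(\CM(Y),d\cdot o)$. A nonzero binary cubic form defines a subscheme of $\BP^1$ of degree three. Labelling it by $o$, we get a map
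$$(\R^4\setminus0)_{hSO(2)}\to\CM(Y)$$
with simply connected source. Rotation through $2\pi/3$ fixes $x^3-3xy^2$ and permutes its three roots cyclically. Hence a $3$-cycle gives a trivial loop, and so does every even permutation.

Now let $\alpha,\beta$ be loops at $d\cdot o$, with $d$ even. The loops $\alpha+d\cdot o$ and $d\cdot o+\beta$ commute. The second is conjugate to $\beta+d\cdot o$ by an even permutation, so is homotopic to it. Thus $\alpha$ and $\beta$ commute in the telescope.
\end{proof}

\section{Homotopy and the approximation property}\label{secApprox}

The first two results of this section are due to Banecki \cite{B2,B3}. The first rests on a projection of the kind used by Lindel \cite{Li}, and the second on Gromov's sprays, as adapted in \cite{BK3}. Their proofs are short, so we include them.

\begin{lemma}\label{retract}
Let $P\subseteq\A^N$ be a smooth irreducible rational closed subvariety and $p\in P(\R)$. There is a rational retraction $r:\A^N\dashrightarrow P$ that is regular at $p$.
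\end{lemma}

\begin{proof}
Let $I$ be the ideal of $P$ and $m=\dim P$. Extend a birational map $P\dashrightarrow\A^m$ to $\A^N$ and compose with its inverse. This gives a rational retraction $F(x)=x+H(x)/\theta(x)$, where $\theta\notin I$ and the entries of $H$ lie in $I$. We may assume that $\theta(p)=0$.

Let $D\subset P$ be the divisor of $\theta$. A general linear projection $\pi:\A^N\to\A^m$ is \'etale on $P$ at $p$ and finite on $D$, and $p$ is the only point of $D$ over $\pi(p)$. Put
$$B'=\CO_{\A^m,\pi(p)}\subseteq B=\CO_{\A^N,p},\qquad \bar B=B/IB.$$
Then $B'\to\bar B/(\theta)$ is finite, and surjective by Nakayama's lemma. Since $B'$ and $\bar B$ have the same completion, the kernel is a principal ideal $(h)$, with $h\bar B=\theta\bar B$. It follows that $B'/(h^2)\cong\bar B/(h^2)$.

So there is a vector $z=a+h^2b$, with $a\in (B')^N$ and $b\in B^N$, which reduces to $x$ modulo $I$. Computing in $\bar B/(h^2)$, we see that the entries of $H(a)$ lie in $h^2B'$, and that $\theta(a)$ is $h$ times a unit. The same then holds for $H(z)$ and $\theta(z)$ in $B$. Take $r=F\circ z$.
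\end{proof}

\begin{theorem}\label{approx}
Let $P$ be a smooth irreducible rational variety and $X$ a compact real algebraic set. A continuous map $f:X\to P(\R)$ that is homotopic to a regular map is a uniform limit of regular maps. If $X$ is nonsingular and $f$ is smooth, then it is a $C^\infty$ limit of regular maps.
\end{theorem}

\begin{proof}
We may assume that $P$ is closed in $\A^N$. Write a retraction from (\ref{retract}) as $r=K/\theta$, with $K,\theta$ polynomial and $\theta(p)\neq0$. For $y\in P$ we have $K(y)=\theta(y)y$. Therefore
$$s(y,v):=r\big(y+\theta(y)^2v\big)=\frac{y+\theta(y)K_1(y,v)}{1+\theta(y)\theta_1(y,v)},$$
with polynomials $K_1,\theta_1$ that vanish at $v=0$. Thus $s$ is regular on a Zariski neighbourhood of $P\times0$, it takes values in $P$, and $s(y,0)=y$. Where $\theta(y)\neq0$, it is a submersion in $v$ at $v=0$. Composing finitely many such maps, with independent variables $v$, we obtain an $s$ for which this holds at every $y\in P(\R)$.

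Apply the inverse function theorem on the orthogonal complement of the kernel of $\partial_vs$. We get a smooth map $v(y,y')$, defined near the diagonal of $P(\R)^2$, with $s(y,v(y,y'))=y'$. Suppose that $g$ is regular and that $(g,f)$ takes values in the domain of $v$. Approximate $v(g,f)$ by a polynomial map $w$. Then $s(g,w)$ is regular and approximates $f$. In the smooth case the approximation can be taken in the $C^\infty$ topology. The theorem follows by cutting the given homotopy into finitely many small steps.
\end{proof}

The following is the step in which the extra sheets are removed.

\begin{theorem}\label{key}
Let $X$ be a compact real algebraic set and $f:X\to S^k$ a continuous map. Suppose that, for some $e\geq0$, the map $f+e\cdot o$ is homotopic in $\CM(Y)^\gp$ to a regular family. Then $f$ is a uniform limit of regular maps.
\end{theorem}

\begin{proof}
The space $X$ is a finite polyhedron. By (\ref{telescope}), after increasing $e$, the homotopy exists in $\CM(Y)$. Put $d=e+1$, and let
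$$\Psi_0:X\to P_d(Y)(\R)$$
send $x$ to the algebra $\R^d$, with its standard basis and the labels $f(x),o,\dots,o$.

Extend this basis along the homotopy. At the other end we get a continuous basis of the vector bundle underlying the regular family. That bundle comes from a finitely generated projective $\CR(X)$-module. So, by the Weierstrass theorem, the basis can be approximated by, and deformed to, a regular one. Hence $\Psi_0$ is homotopic to a regular map.

By (\ref{trace}) and (\ref{approx}), $\Psi_0$ is a uniform limit of regular maps $\Psi_i$. Its image is a compact subset of $P_d^\circ(\R)$. So, for large $i$, the maps $\mathrm{Tr}\circ\Psi_i$ are defined and regular. They converge to $\mathrm{Tr}\circ\Psi_0=f$.
\end{proof}

\section{The obstruction class}\label{secObs}

In this section we express the hypothesis of (\ref{key}) in terms of cobordism.

\begin{notations}\label{cob}
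Let $G=\mathrm{Gal}(\C/\R)$, let $\sigma$ be its sign representation, and let $\rho=1+\sigma$. Taking complex points gives a symmetric monoidal, colimit preserving functor $\re$ from motivic spectra over $\R$ to genuine $G$-spectra \cite{HO}. It sends $\Gm$ to $S^\sigma$, and $\MGL$, with its Thom classes, to the Real cobordism spectrum $\MR$. For a $G$-space $B$, we write $\MR^w(B)$ for the equivariant $\MR$-cohomology in degree $w\rho$. The spheres $S^n$ carry the trivial action.

For a smooth variety $V$, put $\Omega^w(V)=\MGL^{2w,w}(V)$. By \cite{Le,Ho}, this is the algebraic cobordism of \cite{LM}. So $\Omega^*(\Spec\R)$ is the Lazard ring $\BL\cong\MU_*$, which is spanned by classes of smooth projective varieties. Also,
$$\Omega^w(V)=0\ \text{ for } w>\dim V,\qquad \Omega^*(V)\otimes_\BL\Z=CH^*(V).$$
Realization gives maps $\Omega^w(V)\to\MR^w(V(\C))$ that respect products, pull-backs and Gysin maps.
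\end{notations}

We quote the following from \cite[\S4]{E2}; see \cite{E1} for the comparison with Gysin transfers.

\begin{theorem}[Elmanto, Hoyois, Khan, Sosnilo, Yakerson]\label{EHKSY}
The functor $W\mapsto\MGL\wedge W_+$, from smooth varieties to $\MGL$-modules, extends to a symmetric monoidal functor on the category whose morphisms from $U$ to $W$ are $\CF(W)(U)$. A cover $(p,g)$ acts by the Gysin transfer of $p$, followed by $g$. The induced map
$$\CF(W)^\gp\to\Omega^\infty_{\BP^1}(\MGL\wedge W_+)$$
is a motivic equivalence.
\end{theorem}

Realization need not commute with loop spaces, so the topological counterpart of (\ref{EHKSY}) requires a proof. Ours is a delooping argument in the manner of Segal \cite{S}.

\begin{proposition}\label{compare}
For a smooth variety $W$, realization of the map in (\ref{EHKSY}) induces an equivalence of infinite loop spaces
$$\CM(W)^\gp\simeq\Omega^\infty\big(\MR\wedge W(\C)_+\big)^G.$$
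\end{proposition}

\begin{proof}
{\it Step 1: Reduction to one delooping.} Let $E=\MGL\wedge W_+$, and let $E_j$ be the motivic $S^1$-spectrum underlying $E\wedge\Gm^{\wedge j}$. Its realization $T_j$ is a naive $G$-spectrum, that is, a spectrum object in $G$-spaces. Since $E$ is the colimit of the spectra $\Gm^{\wedge -j}\wedge\Sigma^\infty_{\Gm}E_j$, we have
$$(\re\,E)^G=\mathop{\mathrm{colim}}_j\,(\Omega^{j\sigma}T_j)^G.$$
As $E$ is connective, (\ref{EHKSY}) identifies $E_0$ with the motivic localization of the pre-sheaf of spectra $\CF(W)^\gp$. Realization preserves colimits and finite products, hence quotients by $GL_d$ and bar constructions. So $T_0$ has fixed points $\CM(W)^\gp$ and underlying spectrum $\CM'(W)^\gp$.

It is therefore enough to prove that each map $T_j\to\Omega^\sigma T_{j+1}$ is an equivalence. Now $E\wedge\Gm^{\wedge j}$ is a retract of $\MGL\wedge(W\times\Gm^j)_+$. As $W$ is arbitrary, we may assume that $j=0$.

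\smallskip
{\it Step 2: Covers with restricted labels.} A label in $W\times\Gm$ consists of a label in $W$ and a unit $h$ on $Z$. For an open set $C\subseteq\C^*$, consider the submonoid of $\CM'(W\times\Gm)$ where all values of $h$ lie in $C$. Let $A'(C)$ be its group completion. When $C$ is stable under conjugation, define $A(C)$ in the same way from $\CM(W\times\Gm)$. Put $A=\CM(W)^\gp$ and $A'=\CM'(W)^\gp$. We claim the following.
\begin{enumerate}
\item[(a)] If $C$ is star-shaped about $c$, the constant label $h=c$ gives $A'\simeq A'(C)$. If moreover $C$ is stable and $c$ is real, it gives $A\simeq A(C)$.
\item[(b)] Both $A(-)$ and $A'(-)$ take the square of a union $C=C_1\cup C_2$ to a pushout of spectra.
\end{enumerate}
For (a), use the deformation $(1-t)h+tc$.

For (b), it suffices to treat the monoids, since group completion preserves pushouts. Their pushout is the two-sided bar construction. Its $l$-simplices classify covers with a decomposition $Z=Z_0\sqcup\dots\sqcup Z_{l+1}$, where $h$ maps $Z_0$ into $C_1$, $Z_{l+1}$ into $C_2$, and the other pieces into $C_1\cap C_2$. Pull this simplicial stack back to the manifold of real (or complex) points of $P_d(W\times\Gm)$ at which $h$ has values in $C$. Idempotents deform uniquely, so we obtain the nerve of a sheaf of posets. Its stalk at $Z$ consists of the open and closed subschemes $Z'\subseteq Z$ with
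$$h(Z')\subseteq C_1,\qquad h(Z\setminus Z')\subseteq C_2.$$
This poset has a largest element, so its nerve is contractible. A simplicial sheaf with contractible stalks on a manifold has the homotopy type of that manifold, by descent for hypercovers \cite{DI}. Passing to homotopy orbits under $GL_d$ proves (b).

\smallskip
{\it Step 3: The delooping.} Let $R_+,R_-$ be the open right and left half planes, and $D_+,D_-$ the open upper and lower ones. Put
$$R=R_+\sqcup R_-,\qquad D=D_+\sqcup D_-,\qquad L=\C\setminus i\R_{\leq0}.$$
We write cofibres as quotients. By (a), $T_1$ has fixed points $N=A(\C^*)/A(R_+)$ and underlying spectrum $N'=A'(\C^*)/A'(R_+)$. The functor in (\ref{EHKSY}) is monoidal. So the map $T_0\to\Omega^\sigma T_1$ gives a cover the constant label $h=c$, with $c$ running over the unit circle $S^\sigma$.

Constant labels define a natural map $A'\wedge C_+\to A'(C)$. By (a) and (b), it is an equivalence for $L$, for $\bar L$ and for $L\cap\bar L=R$, hence for $\C^*$. Thus $A'\simeq\Omega N'$, which settles the underlying spectra.

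The fixed points of $\Omega^\sigma T_1$ are the fibre of $N\to N'$. The map from $A$ to this fibre is given by the label $-1$ and the path of labels along the upper semicircle. So it factors as
$$A\to\mathrm{fib}\big(A(R)/A(R_+)\to A'(L)/A'(R_+)\big)\to\mathrm{fib}(N\to N').$$
The first map is an equivalence, because $A(R)/A(R_+)\simeq A(R_-)\simeq A$ and $A'(L)/A'(R_+)\simeq0$. The second is an equivalence if
$$A(\C^*)/A(R)\to A'(\C^*)/A'(L)$$
is one. We have $\C^*=R\cup D=L\cup D$ and $D\cap L=D_+\sqcup(D_-\cap R)$. So (b) identifies this map with the map
$$A(D)/A(D\cap R)\to A'(D_-)/A'(D_-\cap R)$$
that takes a real $Z$ to the part of $Z_\C$ on which $\mathrm{Im}\,h<0$. For every open $C\subseteq D_-$, this operation gives an equivalence $A(C\sqcup\bar C)\simeq A'(C)$. Indeed, it is already an equivalence of stacks, whose inverse regards a finite $\C$-scheme as an $\R$-scheme.
\end{proof}

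Next we represent cobordism classes by covers. We use the main theorem of Koll\'ar and Voisin \cite{KV}: {\it for a smooth projective variety $V$ over a field of characteristic zero, $CH^*(V)$ is generated by the push-forwards of products of divisor classes along flat morphisms $W\to V$, with $W$ smooth and projective.}

\begin{proposition}\label{finite}
For $n\geq1$, the group $\Omega^k(Q^n\times Y)$ is generated by classes $[Z\to Q^n\times Y]$, where $Z$ is smooth and is a cover of $Q^n$.
\end{proposition}

\begin{proof}
Consider the classes $p_*\big(c_1(L_1)\cdots c_1(L_r)\big)$, where $W$ is smooth, projective and irreducible, $p:W\to Q^n\times Y$ is flat, and the $L_i$ are line bundles. Their span is an $\BL$-submodule, since $W$ can be multiplied by any smooth projective variety. It surjects onto $CH^*$ by \cite{KV}. By (\ref{cob}) and descending induction on the degree, it is all of $\Omega^*(Q^n\times Y)$.

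Take such a class of degree $k$. Then the fibres of $W\to Q^n$ have pure dimension $r$. Let $H$ be very ample on $W$, and put
$$c(m)=\prod_{i=1}^r c_1(L_i\otimes H^m).$$
Each coefficient of the $m$-series of the universal formal group law is a polynomial in $m$ over $\BL\otimes\mathbb Q$. The ring $\BL$ is torsion free, and Chern classes are nilpotent. So some iterated difference of $c(m)$ vanishes identically. Hence $c(0)$ is an integer combination of values $c(m)$ with $m$ as large as we please.

We may thus assume that each $L_i\otimes H^{-n-1}$ is globally generated. Then vanishing on a given subvariety of positive dimension imposes more than $n$ conditions on the sections of $L_i$. As $\dim Q^n=n$, a general section of $L_1$ vanishes on no component of any geometric fibre. Its zero scheme is smooth by Bertini's theorem. After $r$ such steps we reach a smooth $Z$, of pure dimension $n$ and finite over $Q^n$, which represents the class. Such a morphism $Z\to Q^n$ is flat and a local complete intersection.
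\end{proof}

\begin{definition}
Let $W$ be a smooth projective variety. A class in the group $\MR^w(S^n\times W(\C))$ is {\it algebraic} if it is the restriction of the realization of a class in $\Omega^w(Q^n\times W)$. Let $\Delta\subset Y\times Y$ be the diagonal. The {\it obstruction class} of a continuous map $f:S^n\to S^k\subset Y(\C)$ is
$$\zeta(f)=(f\times1)^*[\Delta]\in\MR^k(S^n\times Y(\C)).$$
It depends only on the homotopy class of $f$.
\end{definition}

\begin{theorem}\label{criterion}
For a continuous map $f:S^n\to S^k$, with $n\geq1$, the following are equivalent.
\begin{enumerate}
\item $f$ is a uniform limit of regular maps.
\item $f$ is homotopic to a regular map.
\item $\zeta(f)$ is algebraic.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (1) implies (2). If $f$ is regular, then $\zeta(f)$ is the restriction of the class of a resolution of the closure of its graph. So (2) implies (3).

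Assume (3). Poincar\'e duality for $Y$, and its realization, give
\begin{align*}
\Omega^k(Q^n\times Y)&=[Q^n_+,\MGL\wedge Y_+],\\
\MR^k(S^n\times Y(\C))&=[S^n_+,\MR\wedge Y(\C)_+]^G.
\end{align*}
By (\ref{compare}), the second group is the group $[S^n,\CM(Y)^\gp]$ of free homotopy classes. The diagonal is dual to the identity of $Y$, so $\zeta(f)$ corresponds to the degree one family $f$. By (\ref{EHKSY}), the class of a smooth cover of $Q^n$ corresponds to the regular family that it defines over $S^n$. So (\ref{finite}) gives regular families $Z_1,Z_2$ with
$$[f]=[Z_1]-[Z_2]\quad\text{in}\quad[S^n,\CM(Y)^\gp]=\Z\cdot o\oplus\pi_n\big(\CM(Y)^\gp\big).$$
A reflection $\tau$ of $S^n$ is regular. It acts by $1$ on the first summand and by $-1$ on the second. Therefore
$$[f]+2\deg(Z_2)\cdot o=[Z_1+\tau^*Z_2],$$
and (1) follows from (\ref{key}).
\end{proof}

\section{Spheres and the approximation property}\label{secSpheres}

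It remains to show that $\zeta(f)$ is always algebraic. Call a class on $S^n\times W(\C)$ {\it reduced} if it vanishes on $\infty\times W(\C)$. Reduced classes are the same as compactly supported classes on $\R^n\times W(\C)$. So reduced classes $x$ on $S^r\times W(\C)$ and $y$ on $S^s\times W(\C)$ have a product $x\wedge y$, which is a reduced class on $S^{r+s}\times W(\C)$.

\begin{proposition}\label{product}
Let $W$ be smooth and projective, and let $r,s\geq1$. If $x$ and $y$ are reduced and algebraic, then $x\wedge y$ is algebraic.
\end{proposition}

\begin{proof}
We omit the factor $W$ from the notation. Put $n=r+s$. Resolve the birational map from $Q^n$ to $Q^r\times Q^s$ that is the identity on $\A^n$. This gives a smooth projective $\Gamma$ and morphisms
$$Q^n\stackrel{\pi}{\longleftarrow}\Gamma\stackrel{\phi}{\longrightarrow}Q^r\times Q^s,$$
with $\pi$ an isomorphism over $\A^n$. We claim that, on complex points,
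\begin{equation}\label{wedge}
\phi(\pi^{-1}(\infty))\subseteq(\infty\times Q^s)\cup(Q^r\times\infty).
\end{equation}
A sequence of points $z\in\C^n$ tends to the point $\infty$ of $Q^n(\C)$ exactly when $\lambda(z)=|q(z)|/(1+\|z\|)$ tends to infinity. For $z=(z',z'')$ we have $\lambda(z)\leq\lambda(z')+\lambda(z'')$. So, along a subsequence, $z'$ or $z''$ tends to the point $\infty$. As $\C^n$ is dense in $\Gamma(\C)$, this proves (\ref{wedge}).

Let $\xi,\eta$ be classes on $Q^r(\C),Q^s(\C)$ that come from algebraic cobordism and restrict to $x,y$. They vanish at $\infty$. So they lift uniquely to classes with supports in the complements $K_r,K_s$ of small invariant open balls about $\infty$. Put $K=K_r\times K_s$. The class $\pi_*\phi^*(\xi\times\eta)$ comes from algebraic cobordism, and it inherits a lift with supports in the compact set $K'=\pi(\phi^{-1}K)$. By (\ref{wedge}), $\infty\notin K'$. Thus $K'\cap S^n$ is a compact subset of $\R^n$.

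Gysin maps with supports commute with restriction to open sets. Over $\C^n$ the map $\pi$ is an isomorphism and $K'\cap\C^n=K\cap\C^n$. So there our class with supports equals $\xi\times\eta$. By excision, its restriction to $S^n$ is $x\wedge y$.
\end{proof}

Let $\Pi_n=\bigoplus_{w\in\Z}\pi^G_{n-w\rho}\MR$ be the $\BL$-module of reduced classes on $S^n$. Forgetting the $G$-action gives a map $\mathrm{res}:\Pi_n\to\MU_*$. Let $a\in\Pi_1$ be the class of the inclusion $S^1\subset S^\rho$. The cofibre sequence $G_+\to S^0\to S^\sigma$ gives an exact sequence
\begin{equation}\label{aseq}
\Pi_{n-1}\stackrel{a}{\longrightarrow}\Pi_n\stackrel{\mathrm{res}}{\longrightarrow}\MU_*.
\end{equation}
Let $v_r\in\MU_{2(2^r-1)}$, $r\geq1$, be the usual classes at the prime $2$. They form part of a system of polynomial generators of $\MU_*/2$. Put $v_0=2$.

\begin{theorem}[Hu--Kriz]\label{HK}
The map $\mathrm{res}:\Pi_0\to\MU_*$ is bijective. If $4\nmid n$, then $\mathrm{res}(\Pi_n)=0$. If $n=2^{j+2}m$ with $m$ odd, then
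$$\mathrm{res}(\Pi_n)\subseteq(2,v_1,\dots,v_j).$$
\end{theorem}

\begin{proof}
This is read off from \cite[\S4]{HK}; see also the appendix of \cite{GM}. The second assertion holds because $\MU_*$ is even and torsion free, and for $n$ even, conjugation acts on the underlying groups by $(-1)^{n/2}$. The third may be checked after localizing at $2$ and passing to homotopy fixed points. There the coefficient ring is generated over $\BL_{(2)}$ by $a$ and by classes in the degrees $2^{r+2}l-w\rho$ ($r\geq0$, $l\in\Z$, suitable $w$) which restrict to $v_r$. A product of these classes can contribute to $\mathrm{res}(\Pi_n)$ only if one factor has $r\leq j$.
\end{proof}

The next result is the analogue for cobordism of Fossum's theorem that vector bundles on spheres are algebraic \cite{Fo}. The use of Pfister forms is suggested by \cite{VY}, where the ideals $(2,v_1,\dots,v_j)$ appear in the cobordism of Pfister quadrics.

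\begin{theorem}\label{algebraic}
For $n\geq1$, every class in $\Pi_n$ is algebraic.
\end{theorem}

\begin{proof}
The class $a$ is the restriction of the class of the point $o\in Q^1$, so it is algebraic. Also $\Pi_0=\BL$ by (\ref{HK}). By induction on $n$ and (\ref{product}), all of $a\Pi_{n-1}$ is algebraic. In view of (\ref{aseq}) and (\ref{HK}), we may assume that $n=2^{j+2}m$, with $m$ odd. Let $J\subseteq\MU_*$ be the ideal of restrictions of algebraic classes in $\Pi_n$. We must show that $J$ contains $2,v_1,\dots,v_j$.

Fix $0\leq r\leq j$. Let $V$ be the projective quadric $z_0^2+\dots+z_{2^r}^2=0$, of dimension $d=2^r-1$. Over the field $\R(V)$, the sum of $2^{r+1}$ squares is an isotropic Pfister form. Hence it is hyperbolic \cite[Chapter X]{La}. Put $n'=n/2$, which is a multiple of $2^{r+1}$. Then the sum of $n'$ squares has a totally isotropic subspace $\Lambda$ of dimension $n'/2$ over $\R(V)$. Take the closure in $Q^{n'}\times V$ of the linear space
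$$\{[u:0:x]:x\in\Lambda\},$$
and resolve its singularities. We get an algebraic class $y\in\MR^{n'/2}(S^{n'}\times V(\C))$. It is reduced, because the closure lies in the hyperplane $v=0$, which misses $\infty$.

Forgetting the action, $y$ is the $n'$-fold suspension of a class $\gamma\in\MU^0(V(\C))$. Over a general point of $V(\C)$, the subspace $\Lambda\subset\C^{n'}$ is isotropic, so $\Lambda\cap\R^{n'}=0$. Our linear space then meets $S^{n'}$ only at $o$, and transversally. Hence $\gamma$ restricts to $\pm1$ at each point of $V(\C)$.

By (\ref{product}), $y\wedge y$ is algebraic, and so is its push-forward along $V$. Therefore
$$t_r:=\int_{V(\C)}\gamma^2\in J\cap\MU_{2d}.$$
For $r=0$, the set $V(\C)$ has two points, and $t_0=2$.

Let $r\geq1$. Then $V(\C)$ is connected and has only even cells. So we can write $\pm\gamma=1+\sum\lambda_i b_i$, where the $\lambda_i\in\MU_*$ have positive degree and $b_i\in\MU^*(V(\C))$. Thus
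$$t_r=[V(\C)]+2\sum_i\lambda_i\int b_i+\sum_{i,l}\lambda_i\lambda_l\int b_ib_l .$$
So $t_r\equiv[V(\C)]$ modulo $2$ and decomposable elements. The characteristic number
$$s_d(V(\C))=2(d+2-2^d)$$
is congruent to $2$ modulo $4$. By Milnor's criterion, $t_r$ is indecomposable in $\MU_*/2$. On the other hand, $t_r\in(2,v_1,\dots,v_j)$ by (\ref{HK}). Comparing degrees, we get
$$t_r\equiv v_r\pmod{(2,v_1,\dots,v_{r-1})}.$$
By induction on $r$, we conclude that $v_r\in J$ for all $r\leq j$.
\end{proof}

\subsection{The consequences}\label{secCons}

We can now settle Conjecture \ref{conj} and Problem \ref{prob}.

\begin{proof}[Proof of Theorem \ref{main}]
By (\ref{approx}), applied to $P=Y$, it is enough to show that each $f:S^n\to S^k$ is homotopic to a regular map. This is clear when $n<k$. Let $n\geq k$, and assume, as we may, that $f(\infty)=\infty$.

Let $\delta$ be the restriction of $[\Delta]-[Y\times\infty]$ to $S^k\times Y(\C)$. It is reduced and algebraic. The class $\zeta(f)$ is the sum of $(f\times1)^*\delta$ and the algebraic class of $Q^n\times\infty$. On reduced cohomology, $f\times1$ acts through the stable class of $f$. So
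$$(f\times1)^*\delta=\pm\,x\wedge\delta,$$
where $x\in\Pi_{n-k}$ is the image of that stable class under the unit of $\MR$. If $n=k$, then $x$ is an integer. If $n>k$, then $x$ is algebraic by (\ref{algebraic}), and $x\wedge\delta$ is algebraic by (\ref{product}). In both cases $\zeta(f)$ is algebraic, and (\ref{criterion}) applies.
\end{proof}

The result for an arbitrary source needs only \S\S\ref{secCovers}--\ref{secApprox}.

\begin{proof}[Proof of Theorem \ref{stable}]
Let $g$ be a regular map that is stably homotopic to $f$. The pointed map $S^k\to\CM(Y)^\gp$, $y\mapsto y-o$, has an infinite loop space as its target. So it factors through $\Omega^\infty\Sigma^\infty S^k$. Hence $f$ and $g$ are homotopic in $\CM(Y)^\gp$, and (\ref{key}) applies with $e=0$.
\end{proof}

\end{document}
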